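# Maximal sections, central sections and projections do not determine a convex body in any dimension $d\ge 3$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a convex body $K\subset\mathbb R^d$ with $0$ in its interior, and $u\in S^{d-1}$, put
$$A_K(u)=\mathrm{vol}_{d-1}(K\cap u^\perp),\quad M_K(u)=\max_t\mathrm{vol}_{d-1}(K\cap(u^\perp+tu)),\quad P_K(u)=\mathrm{vol}_{d-1}(K|u^\perp).$$
Bonnesen asked whether every convex body in $\mathbb R^3$ is determined by $M_K$ and $P_K$, up to translation and reflection in the origin (see [BF, p. 51] and [NRZ1]).

**Previous results.**

- Ryabogin and Yaskin [RY], building on [GV, GSW], found noncongruent bodies with the same $A_K$ and $P_K$ in every dimension.
- Gardner, Ryabogin, Yaskin and Zvavitch [GRYZ] showed that $M_K$ alone does not determine $K$. Nazarov, Ryabogin and Zvavitch [NRZ2] showed that $M_K$ can be constant for a body other than a ball, for every $d\ge3$.
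- For **even** $d\ge4$, Nazarov, Ryabogin and Zvavitch [NRZ1] constructed two essentially different bodies with the same $A_K$, $M_K$ and $P_K$. See [Z] for a recent discussion.

To my knowledge, all odd dimensions, including Bonnesen's case $d=3$, have remained open even for the pair $(M_K,P_K)$. We settle them for the full triple.

**Theorem 1.** *Let $d\ge3$ and $2\le q<\infty$. There are convex bodies of revolution $K_+,K_-\subset\mathbb R^d$, of class $C^q$ with positive curvature and arbitrarily $C^q$-close to a ball, which are not affinely equivalent and satisfy*
$$A_{K_+}\equiv A_{K_-},\qquad M_{K_+}\equiv M_{K_-},\qquad P_{K_+}\equiv P_{K_-}.$$
*Moreover, their sections by any linear subspace have the same volume, and their projections onto any subspace have the same intrinsic volumes.*

In particular, Bonnesen's question has a negative answer in $\mathbb R^3$. We also strengthen the even-dimensional result.

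**Theorem 2.** *For even $d\ge4$ there is a family of continuum many $C^\infty$ bodies, any two of which have all the properties in Theorem 1.*

We do not address Bonnesen's other question, whether constant $M_K$ and constant $P_K$ together characterize balls.

**Method.** As in [RY, NRZ1], our bodies have common polar "caps" and mutually reflected "ears". In even dimensions, finitely many moment conditions make the reflection invisible to the relevant hyperplanes through the caps. In odd dimensions the section integrand is not a polynomial, and this argument is unavailable.

Instead we make the reflection invisible along one curve of noncentral hyperplanes, and choose the caps so that these hyperplanes are nearly maximal. An exact solution is then found by Nash–Moser iteration. The linearized equation is a difference equation on an interval whose step vanishes at both ends. We solve it from one end using one cap, and from the other end using the other cap.

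## 2. Preliminaries

Write points as $(\xi,\xi')$ with $\xi'=(\xi_2,\dots,\xi_d)$. Put $w=|\xi'|^2$ and $p=(d-2)/2$. A body of revolution is $K=\{w\le W(\xi)\}$, and $W$ is its *profile*. The ball $B$ of radius $\sqrt2$ has profile $2-\xi^2$.

The section of $K$ by $H_{\sigma,c}=\{\xi_2=\sqrt\sigma(\xi-c)\}$ has volume $\mathrm{const}_d\sqrt{1+\sigma}\,V_K(\sigma,c)$, where
$$V_K(\sigma,c)=\int\big(W-\sigma(\xi-c)^2\big)_+^p\,d\xi=p\iint_{0\le w\le W(\xi)}\big(w-\sigma(\xi-c)^2\big)_+^{p-1}dw\,d\xi. \tag{1}$$
By rotational symmetry and continuity, $M_K$ is determined by the numbers $\max_cV_K(\sigma,c)$, $\sigma>0$. By Brunn's theorem, a critical point of $V_K(\sigma,\cdot)$ at which $V_K>0$ is a global maximum.

The first assertion of the next lemma is the reflection argument of [GV, GSW, RY].

**Lemma 1.** *Let $K,K'$ be bodies of revolution that are sufficiently $C^2$-close to $B$ and coincide with $B$ for $\frac12\le|\xi|\le1$. Suppose that $K'$ is obtained from $K$ by reflecting in the origin its parts in disjoint sets $\{|\xi|\in J_j\}$, where the $J_j$ are intervals and $K$ agrees with $B$ near the boundary of each set, on the inner side. Then the last sentence of Theorem 1 holds for $K,K'$. If $K'\ne\pm K$, the bodies are not affinely equivalent.*

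*Proof.* There is an origin-symmetric set $\Omega\subset S^{d-1}$ such that the radial function of $K'$ and the 2-jet of its support function agree with those of $-K$ on $\Omega$, and with those of $K$ off $\Omega$. The volume of a central section is an integral over a great subsphere of a power of the radial function. Each intrinsic volume of a projection is such an integral of the support function times an elementary symmetric function of the projection's principal radii [S]. Substituting $u\mapsto-u$ on $\Omega$ proves the first assertion.

Suppose $K'\ne\pm K$. Neither body is an ellipsoid, since an ellipsoid sharing an open piece of boundary with $B$ equals $B$. Normalize both John ellipsoids to the unit ball by maps $(\xi,\xi')\mapsto(a\xi+b,\lambda\xi')$. An affine equivalence then becomes orthogonal. It preserves the axis, because a body with two axes of revolution is a ball.

The original profiles therefore satisfy $W_{K'}(\xi)=\lambda W_K(a\xi+b)$ for some $\lambda>0$, with $|a|$ close to $1$ and $b$ close to $0$. Comparing them near $\xi=3/4$ gives $b=0$, $\lambda=1$ and $a=\pm1$, a contradiction. ∎

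**Tame maps.** We write $\|f\|_k=\max_{j\le k}\sup|f^{(j)}|$ and use Hamilton's calculus of smooth tame maps [H, Part II]. Such a map and each of its derivatives satisfy local estimates $\|\mathcal G(u)\|_k\le C_k(1+\|u\|_{k+r})$, with $r$ independent of $k$.

The class is closed under products, composition, differentiation, integration in parameters, inversion of diffeomorphisms and solution of nondegenerate scalar implicit equations. It is also closed under division by $z-z_0$ of functions vanishing at $z_0$.

We use the inverse function theorem in the following form [H, II.3.1.1 and III.1.1.1]. *If a smooth tame map from an open subset of $C^\infty[0,1]$ to $C^\infty[0,1]$ has an invertible derivative at each point, and the family of inverses is tame, then the map is a local diffeomorphism.*

The chain rule and the usual interpolation inequalities give, for $g=\mathrm{id}+\varepsilon u$ with $\|u\|_2$ bounded and $0\le\varepsilon\le1$,
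$$\big\|(\Phi\circ g)^{(k)}-(g')^k\,\Phi^{(k)}\circ g\big\|_0\le C_k\varepsilon\big(\|\Phi\|_{k-1}+\|u\|_k\|\Phi\|_1\big). \tag{2}$$

**In Sections 3–7, $d$ is odd.** Fix an integer $n$ so large that the odd integer
$$N=2n+2-2p$$
is at least $2q+d+7$.

## 3. The ears

Fix a small even smooth function $e$ that is positive on $(-\frac18,\frac18)$ and zero elsewhere. Let $K_0$ have profile $W_0=2-\xi^2+e$. On $\mathcal R=[0,2]\times[-\frac14,\frac14]$ we have
$$V_B=\mathrm{const}\cdot(1+\sigma)^{-1/2}\Big(2-\frac{\sigma c^2}{1+\sigma}\Big)^{p+1/2}.$$
The difference $V_{K_0}-V_B$ is smooth, small, even in $c$, and independent of $c$ at $\sigma=0$. Hence $\partial_cV_{K_0}=-\sigma c\,G_*$ with $G_*$ smooth and positive on $\mathcal R$.

**Lemma 2.** *Let $\mu>0$. There is a sequence of pairs $(\varepsilon,\phi)$, with $\varepsilon>0$ and $\phi\in C_c^\infty(-\frac14,\frac14)$ odd and nonzero, such that $\varepsilon\phi\to0$ in $C^\infty$ and the following holds. The bodies $K^0_\pm$ with profiles $W_0\pm\varepsilon\phi$ satisfy, on $\mathcal R$,*
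$$V_{K^0_\pm}=E\pm\varepsilon F,\qquad \partial_cE=-\sigma c\,G_2,\qquad F=\sigma^2c\,\big(c^2G_1-(1-\sigma)^{2n}G_0\big). \tag{3}$$
*Here $G_0(\sigma)$, $G_1(\sigma,c)$ and $G_2(\sigma,c)$ are smooth, and along the sequence*
$$\mathbf g:=(\varepsilon,G_0,G_1,G_2)\longrightarrow\mathbf g_*:=(0,\mu^2,1,G_*)\quad\text{in }C^\infty.$$

*Proof.* For odd $\phi\in C_c^\infty(-\frac14,\frac14)$ put
$$T\phi=p\int\phi(\xi)\big(W_0(\xi)-\sigma(\xi-c)^2\big)^{p-1}d\xi\in C^\infty(\mathcal R).$$
We claim that the closure of the range of $T$ contains $\sigma^jc^i$ whenever $i$ is odd and $i<2j$.

Let a continuous linear functional $\nu$ annihilate the range. Let $Z(\xi,w)$ be the odd part in $\xi$ of $\nu[(w-\sigma(\xi-c)^2)^{p-1}]$. It is real analytic for $|\xi|<\frac14$, $w>1$, and it vanishes on the graph of $W_0$.

If $Z\not\equiv0$, write $Z=(w-2+\xi^2)^mZ_1$ with $Z_1$ analytic and $Z_1(\xi,2-\xi^2)\not\equiv0$. Then $Z_1(\xi,W_0(\xi))=0$ for $|\xi|<\frac18$. But $e$ is flat at $\frac18$, so this function has the same Taylor series there as the nonzero analytic function $Z_1(\xi,2-\xi^2)$. This is impossible, so $Z\equiv0$.

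Now expand $Z$ at $w=\infty$. Since $d$ is odd, no binomial coefficient $\binom{p-1}{j}$ vanishes. Thus each polynomial $\nu[\sigma^j(\xi-c)^{2j}]$ is even in $\xi$, and $\nu$ annihilates the stated monomials. The Hahn–Banach theorem proves the claim.

In particular, $F_*=\sigma^2c\,(c^2-\mu^2(1-\sigma)^{2n})$ lies in the closure. It is annihilated by
$$\Lambda F=\big(F_{\sigma c}(0,0),\ (\partial_\sigma^jF_c(1,0))_{0\le j<2n}\big)\in\mathbb R^{2n+1}.$$
By Hermite interpolation, $\Lambda$ is surjective on the span of the $\sigma^jc$, $j\ge1$. Hence $\Lambda T$ is surjective, and it is bijective on some space $\mathcal Z$ of dimension $2n+1$. Choose $\phi_j$ with $T\phi_j\to F_*$. After corrections in $\mathcal Z$ tending to zero, we have $\Lambda T\phi_j=0$.

For any $\phi$ and small $\varepsilon$, the first identity in (3) holds with $E$ even in $c$ and
$$F=F_{\varepsilon,\phi}=\frac p2\int_{-1}^1\!\int\phi\,\big(W_0+t\varepsilon\phi-\sigma(\xi-c)^2\big)^{p-1}d\xi\,dt$$
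odd in $c$. Note that $F_{0,\phi}=T\phi$. For fixed $j$ and small $\varepsilon$, the implicit function theorem gives $\phi\in\phi_j+\mathcal Z$ with $\Lambda F_{\varepsilon,\phi}=0$, and $\phi\to\phi_j$ as $\varepsilon\to0$. Taking $\varepsilon=\varepsilon_j$ small enough, we get $\varepsilon\phi\to0$, $E\to V_{K_0}$ and $F\to F_*$.

Finally, $F(0,c)$ is constant and odd, hence zero. The function $F_\sigma(0,c)$ is an odd polynomial of degree at most two, so it vanishes because $\Lambda F=0$. Together with the other conditions in $\Lambda F=0$, smooth division gives (3) and the convergence of the $G_i$. ∎

## 4. The caps

Let $U=(U_1,U_2)\in C^\infty[0,1]^2$ be small. Put $\iota_1=1$, $\iota_2=-1$ and
$$\psi_i(x)=x^{N/2}U_i(\sqrt x),\qquad X_i(x)=\sqrt{1+x}+\psi_i(x),\qquad 0\le x\le1.$$
Define $K_\pm=K_\pm(U)$ by replacing the spherical caps $\xi=\iota_i\sqrt{2-w}$, $0\le w\le1$, of $K^0_\pm$ by
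$$\xi=\iota_iX_i(1-w).$$
Since $N>2q$, the function $\psi_i(1-|\xi'|^2)$, extended by zero, is $C^q$ with norm $O(\|U\|_q)$. So $K_\pm$ are $C^q$-close to $B$, and they are convex with positive curvature.

**Lemma 3.** *Far enough along the sequence of Lemma 2, $\max_cV_{K_+}=\max_cV_{K_-}$ for all $\sigma>1$ and all small $U$.*

*Proof.* The assertion holds for $K^0_\pm$, since $K^0_-=-K^0_+$. We changed these bodies only inside $\{|\xi|\ge1,\ w\le1\}$, and $H_{\sigma,c}$ misses this set when $|c|<1-\sigma^{-1/2}$. By Brunn's theorem it suffices to show that $V_{K^0_\pm}$ has a maximum in this open range of $c$.

For $1<\sigma\le2$, (3) gives
$$\partial_cV_{K^0_\pm}=-\sigma cG_2+O\big(\varepsilon(c^2+(\sigma-1)^{2n})\big).$$
So there is a maximum with $|c|\le(\sigma-1)/4<1-\sigma^{-1/2}$.

For $\sigma\ge2$, note that $K^0_\pm$ converge to the strictly convex, origin-symmetric body $K_0$, whose only maximal sections are central. By compactness, the distances of the maximal hyperplanes from the origin tend to zero uniformly. These distances equal $|c|\sqrt{\sigma/(1+\sigma)}$. ∎

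For $0\le\sigma\le1$ we use the variables
$$\sigma=1-z^2,\qquad c=z^2\kappa,\qquad 0\le z\le1,\quad |\kappa|\text{ small}.$$
A *coefficient* will mean a function of $z$, and possibly of $\kappa$ or $t\in[-1,1]$, that is a smooth tame function of $(U,\mathbf g)$. If it also depends on an integration parameter $\vartheta\in[0,1]$, we require continuity in $\vartheta$ and estimates uniform in $\vartheta$.

By (1),
$$V_{K_\pm}=E\pm\varepsilon F+Y_1+Y_2,$$
where the contribution $Y_i$ of the $i$-th cap depends only on $U_i$ and vanishes for $U_i=0$. We describe it, omitting the index $i$.

**The endpoint.** The function
$$Q(x)=1-x-\sigma(X(x)-\iota c)^2$$
satisfies $Q'\le-1$ and $Q(0)\ge0\ge Q(1)$. Write its zero as $x=y^2$, $0\le y\le1$. We have
$$\frac{Q(z^2\theta^2)}{z^2}=1-(2-z^2)\theta^2-\sigma\big(z^{N-2}\theta^NU(z\theta)-\iota\kappa\big)\big(2\sqrt{1+z^2\theta^2}+\psi(z^2\theta^2)-\iota c\big).$$
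Extend $U$ past $1$ by a fixed tame linear extension operator, and apply the implicit function theorem near $\theta=(2-z^2)^{-1/2}$. This shows that $y/z$ is a positive coefficient. Differentiating $Q(y^2)=0$ gives
$$y_\kappa=\iota z\sigma\cdot(\text{positive coefficient}). \tag{4}$$

**The kernel.** Write $Q(y^2\vartheta)=y^2(1-\vartheta)g(\vartheta)$, where
$$g(\vartheta)=-\int_0^1Q'\big(y^2(\vartheta+s(1-\vartheta))\big)ds,$$
$$-Q'=2-z^2-2\iota\sigma z^2\kappa X'+\sigma\big(2\sqrt{1+x}\,\psi+\psi^2\big)'.$$
Put $l=p+\frac12\in\mathbb N$. These formulas show that $g=2+z^2g_1$, where $g_1$ and its $\vartheta$-derivatives up to order $l+2$ are coefficients. Indeed, the only terms that are not smooth in $\vartheta$ come from expressions $z^{N-2}\vartheta^{N/2-1}\tilde U(y\sqrt\vartheta)$ with $\tilde U$ smooth, and $l+2\le N/2-1$.

By (1), the first variation of $Y$ in the direction $\dot U$ is
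$$\dot Y=p\int_0^{y^2}Q^{p-1}\dot\psi\,dx=p\,y^{2n+2}\int_0^1(1-\vartheta)^{p-1}g^{p-1}\vartheta^{N/2}\,\dot U(y\sqrt\vartheta)\,d\vartheta. \tag{5}$$
Integrating along $sU$, $0\le s\le1$, shows that $Y/z^{2n+2}$ is a coefficient. It vanishes at $z=0$ if $U(0)=0$. At $z=1$ we have $Q=1-x$, so $y$, $g$ and $Y$ do not depend on $\kappa$ there. Consequently
$$\partial_c(Y_1+Y_2)=\sigma z^{2n}\,\Gamma(z,\kappa) \tag{6}$$
for a coefficient $\Gamma$ that vanishes when $U=0$.

**Abel inversion.** Let $I^\alpha$ be the Riemann–Liouville integral of order $\alpha$ based at $0$, and set
$$\Psi(y)=(I^p\dot\psi)(y^2).$$
In the variable $y=\sqrt x$, the operator $I^\alpha$ is a constant times
$$f\mapsto y^{2\alpha}\int_0^1(1-\vartheta)^{\alpha-1}f(y\sqrt\vartheta)\,d\vartheta,$$
and $\partial_x=(2y)^{-1}\partial_y$. Hence $\dot U\mapsto\Psi$ is a tame isomorphism of $C^\infty[0,1]$ onto $y^{2n+2}C^\infty[0,1]$. Its inverse is given by $\dot\psi=I^{1/2}\partial_x^l[\Psi(\sqrt x)]$.

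Insert this inverse in (5) and use Fubini's theorem:
$$\dot Y=\int_0^{y^2}(y^2-x)^{l-1}\,\tilde g(x/y^2)\,\partial_x^l[\Psi(\sqrt x)]\,dx,$$
$$\tilde g(\vartheta)=\frac p{\sqrt\pi}\int_0^1(1-s)^{p-1}s^{-1/2}\,g\big(\vartheta+s(1-\vartheta)\big)^{p-1}ds.$$
Here $\tilde g$ is a constant plus $z^2$ times a coefficient. Integrating by parts $l$ times gives
$$\dot Y=a\,\Psi(y)+z^2\int_0^1b\,\Psi(y\sqrt\vartheta)\,d\vartheta, \tag{7}$$
where $a=(l-1)!\,\tilde g(1)>0$ and $z^2b=(-1)^l\partial_\vartheta^l[(1-\vartheta)^{l-1}\tilde g]$.

The functions $a,b,b_\vartheta,b_{\vartheta\vartheta}$ are coefficients. Moreover $a_\kappa$ is divisible by $z^2\sigma$, while $b_\kappa$ and $y_\kappa/y$ are divisible by $\sigma$. Use
$$\partial_\kappa[\Psi(y\sqrt\vartheta)]=2\frac{y_\kappa}y\,\vartheta\,\partial_\vartheta[\Psi(y\sqrt\vartheta)] \tag{8}$$
and integrate by parts once more. This gives
$$\frac1{z\sigma}\,\partial_\kappa\Big(z^2\!\int_0^1b\,\Psi(y\sqrt\vartheta)\,d\vartheta\Big)=\beta\,\Psi(y)+z\int_0^1\hat b\,\Psi(y\sqrt\vartheta)\,d\vartheta, \tag{9}$$
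where $\beta,\hat b,\hat b_\vartheta$ are coefficients.

## 5. The equation and its solution at $\varepsilon=0$

For $t\in[-1,1]$ let $V^t=E+t\varepsilon F+Y_1+Y_2$, so that $V^{\pm1}=V_{K_\pm}$. We look for a critical point of the form $c=z^{2n}\gamma$. By (3) and (6), the equation $\partial_cV^t=0$, divided by $\sigma z^{2n}$, reads
$$\gamma G_2=\Gamma(z,z^{2n-2}\gamma)+t\varepsilon\sigma z^{2n}\big(3\gamma^2G_1+\gamma^2c\,\partial_cG_1-G_0\big). \tag{10}$$
For small $U$ and $\varepsilon$ it has a unique small solution $\gamma_t(z)$, which is a coefficient. Put
$$c_t=z^{2n}\gamma_t,\qquad \kappa_t=z^{2n-2}\gamma_t,\qquad y_i^t(z)=y_i(z,\kappa_t(z)).$$
Each $y_i^t$ fixes $0$ and $1$ and is $C^1$-close to $z/\sqrt{2-z^2}$. Hence it is a diffeomorphism of $[0,1]$.

Since $\frac d{dt}V^t(\sigma,c_t)=\varepsilon F(\sigma,c_t)$, Brunn's theorem and (3) give, for $0<z<1$,
$$\max_cV_{K_+}-\max_cV_{K_-}=\varepsilon\sigma^2z^{6n}\,\mathcal F(U,\mathbf g), \tag{11}$$
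where
$$\mathcal F(U,\mathbf g)=\int_{-1}^1\gamma_t\big(\gamma_t^2\,G_1(\sigma,c_t)-G_0(\sigma)\big)\,dt.$$
The map $\mathcal F$ is smooth and tame, including at $\varepsilon=0$. We must solve $\mathcal F(U,\mathbf g)=0$ for some member $\mathbf g$ of the sequence in Lemma 2.

We need an elementary fact about Volterra equations. Consider
$$\alpha\,\Psi'(y)+\beta\,\Psi(y)+z\int_0^1\hat b\,\Psi(y\sqrt\vartheta)\,d\vartheta=f(z),\qquad\Psi(0)=0, \tag{12}$$
where $\alpha,\beta,\hat b,y$ are coefficients, $\alpha$ has no zeros, and $y$ is an increasing diffeomorphism of $[0,1]$. Take $y$ as the independent variable. Picard iteration and Gronwall's inequality give a unique solution, with $\|\Psi\|_1\le C\|f\|_0$.

Differentiating $k$ times expresses $\Psi^{(k+1)}$ through lower derivatives. By induction and interpolation, $\Psi$ is smooth and depends tamely on $f$ and the coefficients. Comparing Taylor series shows that $f\in z^{2n+1}C^\infty$ if and only if $\Psi\in y^{2n+2}C^\infty$.

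**Lemma 4.** *For small $\mu>0$ there is $U^*=(U_1^*,0)$, tending to $0$ in $C^\infty$ as $\mu\to0$, such that $\gamma_t\equiv\mu$ at $(U^*,\mathbf g_*)$. Hence $\mathcal F(U^*,\mathbf g_*)=0$. Also $U_1^*(0)\ne0$, and the functions*
$$\lambda_i(z)=\frac{(\partial_\kappa y_i)(z,\kappa_0(z))}{(y_i^0)'(z)},$$
*evaluated at $(U^*,\mathbf g_*)$, have nonconstant ratio on $(0,1)$.*

*Proof.* Take $\varepsilon=0$, $G_2=G_*$ and $U_2=0$. Then (10) defines a smooth tame map $U_1\mapsto\gamma$ that does not depend on $t$ or $\mu$ and sends $0$ to $0$. Its derivative is
$$\dot\gamma=(\text{positive coefficient})\cdot z^{-2n-1}\cdot\frac{\partial_\kappa\dot Y_1}{z\sigma}.$$
By (4), (7) and (9), the last factor is an operator of the form (12) applied to $\Psi$. So the derivative has a tame family of inverses, and the inverse function theorem gives $U_1^*$. If $U_1^*(0)$ were zero, then $\Gamma(0,\cdot)=0$, and (10) would give $\gamma(0)=0\ne\mu$.

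Now put $c=\mu z^{2n}$ and $\ell_i=X_i(y_i^2)-\iota_ic$. Implicit differentiation of $Q_i(y_i^2)=0$, using $\partial_cQ_i=2\iota_i\sigma\ell_i$ and $\partial_\sigma Q_i=-\ell_i^2$, gives
$$\lambda_i=\frac{\iota_i\,z\sigma}{\ell_i+\iota_i\sigma c'/z}.$$
Both denominators equal $1$ at $z=0$. A constant ratio would therefore force $\ell_1=\ell_2-2\sigma c'/z$.

Since $U_2^*=0$, the functions $y_2^2$ and $\ell_2$ are smooth in $z^2$. The same would then hold for $\ell_1$, for $y_1^2=1-\sigma\ell_1^2$, and for
$$y_1^N\,U_1^*(y_1)=\ell_1+c-\sqrt{1+y_1^2}.$$
But the left side vanishes at $z=0$ to the odd order $N$, a contradiction. ∎

Fix such a $\mu$. From now on, $(U,\mathbf g)$ lies in a small neighborhood of the *base point* $(U^*,\mathbf g_*)$, and $\mathbf g$ is either $\mathbf g_*$ or a member of the sequence of Lemma 2. In particular, $\mathbf g$ is bounded in every $C^k$.

## 6. The linearized equation

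### 6.1. Normal form

The last bracket in (10) equals $2\mu^2$ at the base point. Differentiating (10) in $t$ therefore gives
$$\partial_t\kappa_t=\frac{\varepsilon\omega}{z\sigma}\cdot(\text{positive coefficient}),\qquad\omega=z^{4n-1}\sigma^2. \tag{13}$$
Since the $c_{\pm1}$ are critical points, (11) gives
$$z^{2n+1}D_U\mathcal F[\dot U]=\frac1{\varepsilon\omega}\sum_{i=1}^2\big(\dot Y_i(z,\kappa_1)-\dot Y_i(z,\kappa_{-1})\big). \tag{14}$$

For signs $t_i\in\{\pm1\}$ to be chosen, put
$$\Phi_i=\Psi_i\circ y_i^{t_i},\qquad S_i=(y_i^{t_i})^{-1}\circ y_i^{-t_i}=\mathrm{id}-\varepsilon v_i.$$
By (4) and (13), $v_i/\omega$ is a coefficient without zeros, also at $\varepsilon=0$. At the base point, $|v_1/v_2|=|\lambda_1/\lambda_2|$. Define
$$D_i\Phi=\frac{\Phi-\Phi\circ S_i}{\varepsilon v_i}=\int_0^1\Phi'(z-s\varepsilon v_i(z))\,ds.$$

Substitute (7) in (14). For the first term of (7), use
$$a(\kappa_1)\big[\Psi(y^1)-\Psi(y^{-1})\big]+\big[a(\kappa_1)-a(\kappa_{-1})\big]\Psi(y^{-1}),$$
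where the superscripts are values of $t$. For the second term, integrate (9) along $\kappa_t$ using (13). Then (14) becomes
$$L\Phi=\sum_{i=1}^2\big(\alpha_iD_i\Phi_i+B_i\Phi_i\big), \tag{15}$$
where the $\alpha_i$ are coefficients without zeros. Each $B_i$ is a finite sum of operators of the following two types and of their integrals in $t$:

- **(a)** $\Phi\mapsto\beta\cdot\Phi\circ(\mathrm{id}+\varepsilon u)$, with coefficients $\beta$ and $u$.
- **(b)** $\Phi\mapsto z\int_0^1\hat b\,\Psi(y_i^t\sqrt\vartheta)\,d\vartheta$, where $\Psi=\Phi\circ(y_i^{t_i})^{-1}$ and $\hat b,\hat b_\vartheta$ are coefficients.

Operators of type (b) gain one derivative. To see this, differentiate once in $z$, use the analogue of (8), and integrate by parts in $\vartheta$. Since $z/y_i^t$ is a coefficient, the result contains no derivative of $\Psi$.

Formula (15) also defines $L$ at $\varepsilon=0$. In all cases $L$ maps $\mathcal X=(z^{2n+2}C^\infty)^2$ into $\mathcal Y=z^{2n+1}C^\infty$.

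### 6.2. A good coordinate

By Lemma 4, at the base point $v_1'/v_1\ne v_2'/v_2$ somewhere in $(0,1)$. Relabeling the two unknowns if necessary, we have $v_1'/v_1>v_2'/v_2$ on some interval $[z_2,z_1]\subset(0,1)$ with $z_2<z_1$. Choose the signs $t_i$ so that $v_1>0>v_2$ on $(0,1)$, and set
$$J_1=[0,z_1],\qquad J_2=[z_2,1].$$

We have $v_1'/v_1\to+\infty$ at $0$ and $v_2'/v_2\to-\infty$ at $1$. So there is $h\in C^\infty[0,1]$ with $h<v_1'/v_1$ on $J_1$ and $h>v_2'/v_2$ on $J_2$. Let $\tau$ be the increasing diffeomorphism of $[0,1]$ with $(\log\tau')'=-h$. At $\varepsilon=0$, passing to the coordinate $\tau$ multiplies $v_i$ by $\tau'$.

In the rest of this section we use this coordinate and call it $z$ again. The structure of (15) is unchanged, and for some $c_0>0$,
$$v_1'/v_1\ge c_0\ \text{ on }J_1,\qquad v_2'/v_2\le-c_0\ \text{ on }J_2. \tag{16}$$
These inequalities persist near the base point, because each $v_i$ is a fixed function times a coefficient without zeros.

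Fix $r\ge2$ that bounds the loss of derivatives in the finitely many coefficients above, in $\mathcal F$, in their first two derivatives with respect to $(U,\mathbf g)$, and in the Abel inversion. Enlarging $r$, we may take the neighborhood of $U^*$ to be a $C^r$-ball on which all the coefficients are bounded in $C^2$. Write
$$\langle U\rangle_k=1+\|U\|_{k+r},\qquad [f]_k=\|f\|_{k-1}+\langle U\rangle_k\|f\|_2.$$
For $k\ge3$ and $\varepsilon$ small depending on $k$, the product rule, interpolation and (2) give
$$\|B_i\Phi\|_k\le C\|\Phi\|_k+C_k[\Phi]_k,\qquad C\text{ independent of }k. \tag{17}$$
Indeed, in type (a) the highest derivative is multiplied by $\beta(1+\varepsilon u')^k$, which is at most $2|\beta|$ in modulus. Type (b) contributes only to the second term.

### 6.3. Solving from one end

**Lemma 5.** *Let $i\in\{1,2\}$ and let $\varepsilon>0$ be small. For $f\in C^\infty(J_i)$ there is a unique $\Phi\in C^\infty(J_i)$ that satisfies $D_i\Phi=f$ and vanishes at the endpoint of $[0,1]$ contained in $J_i$. For $k\ge3$ and $\varepsilon$ small depending only on $k$,*
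$$\|\Phi\|_2\le C\|f\|_2,\qquad [\Phi]_k\le C_k[f]_k,\qquad \|\Phi\|_k\le\frac Ck\|f\|_k+C_k[f]_k,$$
*with $C$ independent of $k$. If $i=1$ and $f=O(z^{2n+1})$, then $\Phi=O(z^{2n+2})$.*

*Proof.* After reflecting the interval if $i=2$, we work on an interval $[0,z_0]$ with $S=\mathrm{id}-\eta$ and $\eta=\varepsilon v$. Here $v$ vanishes at $0$ to a finite order $m\ge2$, is positive elsewhere, and satisfies $v'\ge c_0v$. Thus $0<S'\le1$, and the iterates satisfy $S^j(z)=O(j^{-1/(m-1)})$ uniformly in $z$, for fixed $\varepsilon$.

*Existence.* Any solution equals $\sum_{j\ge0}(\eta f)\circ S^j$. This gives uniqueness and the bound $|\Phi(z)|\le z\sup_{[0,z]}|f|$, hence the last assertion.

Since $Dz^j=jz^{j-1}+O(z^j)$, Borel's lemma gives a smooth $\Phi_0$ with $\Phi_0(0)=0$ such that $f_0=f-D\Phi_0$ is flat at $0$. Because $0<S'\le1$, induction on the order shows that each derivative of $S^j$ grows at most polynomially in $j$. Hence $\Phi_0+\sum_j(\eta f_0)\circ S^j$ converges in $C^\infty$ to a solution.

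*A maximum principle.* Take $\varepsilon$ so small that $k\eta'\le\frac12$. For $j\le k$ put
$$\mathcal D_j\varphi=\int_0^1\varphi'(z-s\eta)(1-s\eta')^j\,ds.$$
Integration by parts gives
$$\eta\,\mathcal D_j\varphi=(1-\eta')^j\big(\varphi(z)-\varphi(z-\eta)\big)+j\eta'\int_0^1(1-s\eta')^{j-1}\big(\varphi(z)-\varphi(z-s\eta)\big)ds.$$
So $\mathcal D_j\varphi\ge0$ at any maximum point $z>0$ of $\varphi$. Also $\mathcal D_jz\ge\frac12$. If $\lambda>2\|\mathcal D_j\varphi\|_0$, the functions $\pm\varphi-\lambda z$ must therefore attain their maxima at $0$. Hence
$$|\varphi(z)-\varphi(0)|\le2z\,\|\mathcal D_j\varphi\|_0.$$

By (2), differentiating $D\Phi=f$ gives $f^{(j)}=\mathcal D_j\Phi^{(j)}+R_j$, where
$$\|R_j\|_0\le C_j\varepsilon(\|\Phi\|_j+\|v\|_j\|\Phi\|_2).$$
At $0$, the identity of order $j-1$ reads $\Phi^{(j)}(0)=f^{(j-1)}(0)-R_{j-1}(0)$. So for all $j\le k$,
$$|\Phi^{(j)}(z)|\le\|f\|_{k-1}+2z\|f\|_k+C_k\varepsilon\big(\|\Phi\|_k+\|v\|_k\|\Phi\|_2\big). \tag{18}$$
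This holds for every $k\ge2$. Absorbing the last term, first for $k=2$ and then in general, we get
$$\|\Phi\|_2\le C\|f\|_2,\qquad\|\Phi\|_k\le C_k\big(\|f\|_k+\|v\|_k\|f\|_2\big). \tag{19}$$
Applied with $k-1$ in place of $k$, this gives $[\Phi]_k\le C_k[f]_k$.

*The factor $1/k$.* Let $|\Phi^{(k)}|$ attain its maximum at $z$. If $z\le1/k$, then (18) and (19) give, for small $\varepsilon$,
$$|\Phi^{(k)}(z)|\le\frac3k\|f\|_k+C_k[f]_k.$$
If $z\ge1/k$, differentiate $\Phi-\Phi\circ S=\eta f$ a total of $k$ times. By (2) and maximality,
$$\big(1-(1-\eta')^k\big)\,|\Phi^{(k)}(z)|\le\eta\,\|f\|_k+C_k\varepsilon[f]_k.$$
Here $1-(1-\eta')^k\ge k\eta'/2\ge kc_0\eta/2$, and $\eta(z)\ge\varepsilon/C_k$. Therefore
$$|\Phi^{(k)}(z)|\le\frac2{c_0k}\|f\|_k+C_k[f]_k.\qquad∎$$

### 6.4. Gluing

**Proposition 6.** *There are $k_0\ge\max(q,r)$, $\rho>0$ and $C$ with the following property, where $k_1=k_0+24r$. Let $\|U-U^*\|_{k_0+r}\le\rho$, and let $\mathbf g$ be far enough along the sequence of Lemma 2. For every smooth $f$ there is a smooth $u$ that makes $\|D_U\mathcal F[u]-f\|_{k_0}$ as small as we wish and satisfies*
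$$\|u\|_{k_0-r}\le C\|f\|_{k_0},\qquad\|u\|_{k_1-r}\le C\big(\|f\|_{k_1}+\langle U\rangle_{k_1}\|f\|_{k_0}\big).$$
*The constants do not depend on $\mathbf g$.*

*Proof.* By (14) and Abel inversion, it suffices to solve $L\Phi=f$ approximately, for $f\in\mathcal Y$ and $\Phi\in\mathcal X$, with the corresponding bounds on $\|\Phi\|_{k_0}$ and $\|\Phi\|_{k_1}$.

*High frequencies.* Take a smooth partition of unity $\chi_1+\chi_2=1$ with $\operatorname{supp}\chi_1\subset[0,z_1)$ and $\operatorname{supp}\chi_2\subset(z_2,1]$. Solve $D_i\Phi_i=f/\alpha_i$ on $J_i$ by Lemma 5, and put
$$\mathcal Pf=(\chi_1\Phi_1,\chi_2\Phi_2)\in\mathcal X.$$
Since $D_i(\chi\Phi)=\chi D_i\Phi+(D_i\chi)\,\Phi\circ S_i$, we have
$$(L\mathcal P-I)f=\sum_i\big(\alpha_i(D_i\chi_i)\,\Phi_i\circ S_i+B_i(\chi_i\Phi_i)\big).$$
For small $\varepsilon$ the first term is supported in $J_i$ and is of type (a). By (17) and Lemma 5,
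$$\|(L\mathcal P-I)f\|_k\le\frac{C_*}k\|f\|_k+C_k[f]_k, \tag{20}$$
with $C_*$ independent of $k$. Fix $k_0\ge\max(24C_*,\,2n+1,\,q,\,r)$. We use (20) only for $k=k_0$ and $k=k_1$, so one smallness condition on $\varepsilon$ suffices. We also require $\rho\le1$, so that $\langle U\rangle_{k_0}$ is bounded.

*Low frequencies.* Let $L_*$ be $L$ at the base point. With $\Phi_2=0$, the equation $L_*\Phi=f$ has the form (12) in the original coordinate. Hence $L_*$ has a continuous linear right inverse $R_*:\mathcal Y\to\mathcal X$.

Fix a probability density $\chi\in C_c^\infty(0,1)$. Let $\Pi f$ be the function
$$z\mapsto\int f((1-\delta)z+\delta s)\,\chi(s)\,ds$$
minus its Taylor polynomial of degree $2n$ at $0$. Then $\Pi$ maps $C^0$ continuously into $\mathcal Y$. For $f\in\mathcal Y$ the subtracted polynomial is $O(\delta\|f\|_{2n+1})$. So for small $\delta$ and $k\in\{k_0,k_1\}$,
$$\|f-\Pi f\|_k\le3\|f\|_k,\qquad\|f-\Pi f\|_{k-1}\le C_k\delta\|f\|_k.$$

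*Combining the two.* Put $\tilde{\mathcal P}=\mathcal P(I-\Pi)+R_*\Pi$. The error operator on $\mathcal Y$ is
$$\mathcal E=L\tilde{\mathcal P}-I=(L\mathcal P-I)(I-\Pi)+(L-L_*)R_*\Pi.$$
By (20), the first summand has $C^{k_0}$ operator norm at most $\frac18+C\delta$. Fix $\delta$ so that this is at most $\frac14$.

The operator $R_*\Pi$ is now a fixed smoothing operator. Hence the second summand has $C^{k_0}$ norm at most $\frac14$ once $\rho$ is small and $\mathbf g$ is close to $\mathbf g_*$. It also maps $C^0$ to $C^{k_1}$ with norm at most $C\langle U\rangle_{k_1}$. Using (20) for $k_1$ and interpolating $\|f\|_{k_1-1}$, we obtain
$$\|\mathcal Ef\|_{k_0}\le\tfrac12\|f\|_{k_0},\qquad\|\mathcal Ef\|_{k_1}\le\tfrac12\|f\|_{k_1}+C\langle U\rangle_{k_1}\|f\|_{k_0}.$$
Thus
$$\|\mathcal E^jf\|_{k_1}\le2^{-j}\big(\|f\|_{k_1}+2Cj\langle U\rangle_{k_1}\|f\|_{k_0}\big).$$
The smooth functions $\Phi=\tilde{\mathcal P}\sum_{j<J}(-\mathcal E)^jf$ therefore satisfy the required bounds uniformly in $J$. Finally, $L\Phi-f=-(-\mathcal E)^Jf$ tends to $0$ in $C^{k_0}$. ∎

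## 7. Proof of Theorem 1 for odd $d$

We use Moser's form of Newton's method [M]. Let $\Sigma_\theta$, $\theta\ge1$, be standard smoothing operators on $[0,1]$, so that for $i\le j$,
$$\|\Sigma_\theta u\|_j\le C\theta^{j-i}\|u\|_i,\qquad\|u-\Sigma_\theta u\|_i\le C\theta^{i-j}\|u\|_j.$$
Put $\theta_{j+1}=\theta_j^{3/2}$ and $U^0=U^*$. Given $U^j$ in the ball of Proposition 6, set
$$e_j=\|\mathcal F(U^j,\mathbf g)\|_{k_0},\qquad m_j=\langle U^j\rangle_{k_1}.$$
If $e_j=0$, stop. Otherwise apply Proposition 6 to $f=\mathcal F(U^j,\mathbf g)$, with error at most $e_j^2$, to get $u_j$. Put
$$U^{j+1}=U^j-\Sigma_{\theta_j}u_j.$$

We have $\|u_j\|_{k_0-r}\le Ce_j$ and $\|u_j\|_{k_1-r}\le Cm_j$. As long as the iterates stay in the ball, Taylor's formula and tameness give
$$\|U^{j+1}-U^j\|_{k_0+r}\le C\theta_j^{2r}e_j,\qquad m_{j+1}\le C\theta_j^{2r}m_j,\qquad e_{j+1}\le C\theta_j^{4r}e_j^2+C\theta_j^{-22r}m_j,$$
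with $C$ independent of $j$ and $\mathbf g$.

If $\theta_0$ is large, these inequalities propagate the bounds
$$e_j\le\theta_j^{-10r},\qquad m_j\le\theta_j^{6r}.$$
They also keep the iterates in the ball, since $\sum_jC\theta_j^{-8r}<\rho$ for large $\theta_0$.

Fix such a $\theta_0$ with $m_0\le\theta_0^{6r}$. Since $\mathcal F(U^*,\mathbf g_*)=0$, we can then choose $\mathbf g$ so far along the sequence of Lemma 2 that $e_0\le\theta_0^{-10r}$. The iterates converge in $C^{k_0+r}$ to some $U$, and $e_j\to0$.

The bodies $K_\pm(U^j)$ converge in $C^q$ to $K_\pm=K_\pm(U)$. Maximal section volumes are continuous under this convergence. So (11) and Lemma 3 give $M_{K_+}\equiv M_{K_-}$.

The bodies $K_\pm$ are reflections of each other for $|\xi|<\frac12$ and coincide elsewhere. They agree with $B$ for $\frac14\le|\xi|\le1$. We have $K_+\ne K_-$ because $\phi\ne0$. We may take $\rho<|U_1^*(0)-U_2^*(0)|/2$, so that $U_1\ne U_2$ and $K_+\ne-K_-$. Lemma 1 now gives the remaining equalities and the affine inequivalence.

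Finally, $e$, $\mu$, $\rho$ and $\varepsilon\phi$ can be taken arbitrarily small, in this order. So the bodies can be made arbitrarily $C^q$-close to $B$. ∎

## 8. Even dimensions: proof of Theorem 2

Now $p$ is a positive integer. We apply the Borsuk–Ulam argument of [NRZ1] to infinitely many pairs of ears.

Take disjoint open intervals $J_j\subset(\frac14,\frac12)$, $j\ge1$, and let $I_j$ be the closed middle third of $J_j$. For odd $\phi$ supported in $I_j\cup(-I_j)$, the expression
$$\Delta[\phi]=\int\Big[\big(2-\xi^2+\phi-\sigma(\xi-c)^2\big)^p-\big(2-\xi^2-\sigma(\xi-c)^2\big)^p\Big]d\xi$$
is a polynomial in $(\sigma,c)$ of bounded degree. It satisfies $\Delta[-\phi](\sigma,c)=\Delta[\phi](\sigma,-c)$.

Fix a small $\delta>0$. Apply the Borsuk–Ulam theorem to $\Delta$ on a small sphere in a space of such $\phi$ of large finite dimension. We get a smooth $\phi_j\ne0$ with $\|\phi_j\|_{j+q}\le\delta2^{-j}|J_j|$ and
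$$\Delta_j:=\Delta[\phi_j]=\Delta[-\phi_j].$$
In particular $\Delta_j$ is even in $c$.

For each sequence of signs $\tau=(\tau_j)$ with $\tau_1=1$, let $K_\tau$ have the $C^\infty$ profile $2-\xi^2+\sum_j\tau_j\phi_j$. By Lemma 1, it remains only to show that $M_{K_\tau}$ is independent of $\tau$. Fix $\sigma>0$ and put $x_0=\sqrt{2/(1+\sigma)}$.

Suppose first that $x_0\notin\bigcup_jI_j$. At $c=0$ the interval of integration in (1) is $[-x_0,x_0]$, and
$$\partial_cV_{K_\tau}(\sigma,0)=\sum_{I_j\subset(0,x_0)}\partial_c\Delta_j(\sigma,0)=0.$$
So the central section is maximal, and its volume is independent of $\tau$ by Lemma 1.

Suppose next that $x_0\in I_j$, so that $7\le\sigma\le31$. There is an absolute constant $c_1>0$ such that, for $|c|\le c_1|J_j|$, the endpoints of the interval of integration lie in $\pm J_j$. For these $c$,
$$V_{K_\tau}(\sigma,c)=V_j(\sigma,\tau_jc)+\sum_{J_i\text{ left of }J_j}\Delta_i(\sigma,c), \tag{21}$$
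where $V_j$ corresponds to the profile $2-\xi^2+\phi_j$.

It follows that $|\partial_cV_{K_\tau}(\sigma,0)|\le C\delta|J_j|$. Closeness to $B$ gives $\partial_c^2V_{K_\tau}\le-1/C$ on the same range of $c$, with $C$ independent of $j$ and $\tau$. So for small $\delta$ the maximum is attained in that range. The sum in (21) is even in $c$, and hence the maximum does not depend on $\tau$.

This proves Theorem 2, and with it Theorem 1 for even $d$. ∎
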